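\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Soliton resolution with moving potentials]{Soliton Resolution for the Defocusing Energy Critical Wave Equation with Moving Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the defocusing quintic wave equation in $\R^3$ with finitely many potentials moving at distinct subluminal velocities. There is no smallness, symmetry or spectral assumption, and the potentials need only decay like $\jb{x}^{-\beta}$ with $\beta>2$. Every finite energy solution is bounded in the energy space and, once a free wave is subtracted, converges in that space to the set of multisolitons. For an open dense set of potentials it converges to a single multisoliton. The result is new even for one potential at rest, where it was known in the radial case. The main step is a rigidity theorem: a localized solution with neither incoming nor outgoing radiation is static.
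\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes the long time behavior of all real finite energy solutions of
\begin{equation}\label{eq:main}
\partial_{tt}u-\Delta u+\sum_{j=1}^{m}V_j(x-v_jt)u+u^5=0,\qquad x\in\R^3,
\end{equation}
where the velocities $v_1,\dots,v_m\in\R^3$ are distinct and $|v_j|<1$. A potential with a large negative part traps solitons and carries them along. We show that every solution splits into such solitons and a free wave.

\smallskip

Equation \eqref{eq:main} was studied by G.~Chen \cite{Ch}, using the linear theory in \cite{Ch2}. For potentials decaying like $\jb x^{-\beta}$ with $\beta>3$, and solitons whose linearized operators have no zero eigenvalue or resonance, he constructed pure multisolitons. He also proved that small perturbations at a late time scatter back to the multisoliton, up to finitely many unstable directions. These results are local in phase space.

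Large data have been treated when $m=1$ and $v_1=0$. Jia, Liu and Xu \cite{JLX} proved the resolution for radial potentials and radial data, by the channel of energy method of Duyckaerts, Kenig and Merle \cite{DKM}; see also \cite{JLSX1}. Without symmetry, Jia, Liu, Schlag and Xu \cite{JLSX2} showed for generic potentials that the data scattering to a given steady state form a manifold. They left open the behavior of general solutions, and noted that neither the radial channel estimate nor an effective monotonicity formula is available.

For the focusing equation without potential, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} resolved bounded nonradial solutions along a sequence of times. Very recently X.~Chen, Holmer and Shen \cite{CHS2} obtained a resolution of bounded global solutions along a subsequence of any sequence of times, and classified the solutions with the compactness property. They also showed that the profile of a soliton can fail to converge \cite{CHS1}. In that setting, stationarity along some sequence of times comes from identities of virial type. A trapping potential adds a term with no sign to these identities, so a different mechanism is needed here.

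\smallskip

We fix $\beta>2$ and assume only that each $V_j$ belongs to the Banach space
\begin{equation}
Y:=\Big\{V\in C(\R^3;\R):\ \|V\|_Y:=\sup_x\,\jb x^{\beta}|V(x)|<\infty\Big\}.
\end{equation}
Write $u[t]=(u(t),\partial_tu(t))$ and $\cH=\dot H^1\times L^2$. By a solution we mean one with $u[\cdot]\in C(\R;\cH)$ and $u\in L^5_{t,\mathrm{loc}}L^{10}_x$. There is exactly one for each initial datum in $\cH$; see Section \ref{sec:prelim}.

To describe the solitons, recall the Lorentz boost. After a rotation let $v=|v|e_1$, and put $\gamma=(1-|v|^2)^{-1/2}$. The \emph{rest frame} of $v$ has coordinates
\begin{equation}\label{eq:boost}
t'=\gamma(t-|v|x_1),\qquad x'=\big(\gamma(x_1-|v|t),x_2,x_3\big).
\end{equation}
In this frame a function of $x-vt$ is independent of time. A \emph{static state} of the $j$-th potential is a solution $W\in\dot H^1$ of
\begin{equation}\label{eq:static}
-\Delta W+(v_j\cdot\nabla)^2W+V_jW+W^5=0,
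\end{equation}
so that $W(x-v_jt)$ solves \eqref{eq:main} with the other potentials removed. The set $\Sigma_j$ of static states contains $0$. It is the critical set of
\begin{equation}
J_j(W):=\int\frac{|\nabla W|^2-(v_j\cdot\nabla W)^2}{2}+\frac{V_jW^2}{2}+\frac{W^6}{6}\,dx .
\end{equation}
To $\bW=(W_1,\dots,W_m)\in\prod_j\Sigma_j$ we associate the \emph{multisoliton}
\begin{equation}
\bW[t]:=\sum_{j=1}^m\big(W_j,\,-v_j\cdot\nabla W_j\big)(\cdot-v_jt).
\end{equation}
A \emph{free wave} is a finite energy solution of $\partial_{tt}u-\Delta u=0$. We can now state the main result.

\begin{thm}[Soliton resolution]\label{thm:main}
Let $V_1,\dots,V_m\in Y$, and let $u$ be any solution of \eqref{eq:main}. Then $\sup_{t\in\R}\|u[t]\|_{\cH}<\infty$. Moreover, there are a free wave $u_+$ and nonempty compact connected sets $\Omega_j\subset\Sigma_j$, with $J_j$ constant on $\Omega_j$, such that
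\begin{equation}\label{eq:resolution}
\lim_{t\to\infty}\ \inf_{\bW\in\Omega_1\times\dots\times\Omega_m}\big\|u[t]-\bW[t]-u_+[t]\big\|_{\cH}=0 .
\end{equation}
The analogous statement holds as $t\to-\infty$.
\end{thm}

If $\Sigma_j$ is finite then $\Omega_j$ is a point. This is the typical case.

\begin{thm}[Asymptotic completeness of multisolitons]\label{thm:generic}
There are open dense sets $\mathcal O_j\subset Y$, with $\mathcal O_j$ depending only on $v_j$, such that $\Sigma_j$ is finite for $V_j\in\mathcal O_j$. If $V_j\in\mathcal O_j$ for all $j$, then for every solution $u$ of \eqref{eq:main} there are $\bW\in\prod_j\Sigma_j$ and a free wave $u_+$ such that
\begin{equation}\label{eq:scatter}
\lim_{t\to\infty}\big\|u[t]-\bW[t]-u_+[t]\big\|_{\cH}=0 .
\end{equation}
\end{thm}

Thus the conclusion of the stability theorem \cite[Theorem 1.2]{Ch} holds for all data, with a multisoliton that depends on the solution. Near a stable multisoliton we can also identify the limit.

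\begin{thm}[Asymptotic stability]\label{thm:stab}
Let $V_1,\dots,V_m\in Y$. Suppose each $W_j$ is a local minimizer of $J_j$ and an isolated point of $\Sigma_j$. For every small $\eta>0$ there are $\eta',T>0$ with the following property. If a solution satisfies $\|u[t_0]-\bW[t_0]\|_\cH\le\eta'$ at some $t_0\ge T$, then $\sup_{t\ge t_0}\|u[t]-\bW[t]\|_\cH\le\eta$, and \eqref{eq:scatter} holds with this $\bW$.
\end{thm}

The stable states of \cite{Ch} have positive definite Hessian, so Theorem \ref{thm:stab} contains \cite[Theorem 1.2]{Ch}. It also allows $2<\beta\le3$ and degenerate minimizers. We do not claim that $\Omega_j$ is a point for every potential. In view of \cite{CHS1}, this may be false when $\Sigma_j$ contains a continuum.

\smallskip

There are two main difficulties. The first is that the energy is not conserved. We bound it with the dilation multiplier used by Struwe \cite{St}. Near each potential we deform this multiplier, slowly on a logarithmic scale, into the time translation of the rest frame, and Hardy's inequality absorbs the errors. We then add a localized energy--momentum functional of the kind used by Martel and Merle \cite{MM}. Vector fields adapted to moving centers go back to Graf's work on the Schr\"odinger charge transfer model \cite{Gr}.

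The second difficulty is to show that what remains near a potential becomes static. Let
\begin{equation}\label{eq:G}
G_\pm F(t,x):=\frac1{4\pi}\int_{\R^3}\frac{F(t\pm|x-y|,y)}{|x-y|}\,dy
\end{equation}
be the advanced and retarded integrals. In the rest frame, a local limit $U$ of $u$ satisfies
\[
U=G_+(-VU-U^5)=G_-(-VU-U^5),
\]
which says that $U$ neither emits nor receives radiation. We first prove $|U|\lesssim\jb x^{-1}$. Next we show that all multipole moments of the source of $U(t+\tau)-U(t)$ vanish, so that this difference decays faster than any power of $|x|$, uniformly in time. A Carleman estimate then forces it to be zero.

Several ideas in this step have a history. Limits of trajectories are studied through the absence of radiation in \cite{KSK,Tao}. The scheme of proving stationarity to infinite order and then applying unique continuation comes from general relativity; see Alexakis and Schlue \cite{ASc}, who assume expansions at null infinity. No such expansion is available for finite energy solutions. Its place is taken by Lemma \ref{lem:division}, a time-dependent counterpart of the decay bootstrap used by Agmon \cite{Ag} for embedded eigenvalues. The Carleman estimate is essentially due to Alexakis and Shao \cite{ASh}. Pointwise bounds by Hardy's inequality on light cones go back to Rauch \cite{Ra}.

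\subsection*{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, $\partial=(\partial_t,\nabla)$ and $\Box=\partial_{tt}-\Delta$. The space $\dot H^1$ consists of the functions in $L^6(\R^3)$ with gradient in $L^2$, and $S(t)$ is the unitary free wave group on $\cH$. We set
\begin{gather*}
z_j=x-v_jt,\qquad d(t,x)=\min_j|z_j|,\qquad \cV=\sum_jV_j(z_j),\qquad f=-\cV u-u^5,\\
e=\tfrac12|\partial u|^2+\tfrac16u^6,\qquad \cL=u_t^2-e,\qquad E(t)=\int e\,dx .
\end{gather*}
In expressions involving $u$, $V_j$ stands for $V_j(z_j)$. Implicit constants depend on the potentials and velocities. After Proposition \ref{prop:energy} they may also depend on $u$.

\subsection*{Organization}
Section \ref{sec:prelim} collects facts on static states and on the Cauchy problem. The three theorems are proved in Section \ref{sec:main}. The Appendix contains the linear results on traces, non-radiating sources and unique continuation. Its proofs do not use Sections \ref{sec:prelim} and \ref{sec:main}.

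\section{Preliminaries: Static States and the Cauchy Problem}\label{sec:prelim}

We fix one velocity $v$, drop the index $j$, and write $J_V$ and $\Sigma(V)$ when the potential varies. Equip $\dot H^1$ with the equivalent norm $\|W\|_v^2=\int|\nabla W|^2-(v\cdot\nabla W)^2$. The functional $J$ is smooth. Since $V+5W^4\in L^{3/2}$, its Hessian $J''(W)$ is a compact perturbation of the identity.

By elliptic regularity, static states and elements of $\ker J''(W)$ are continuous and lie in $H^2_{\rm loc}$. Testing \eqref{eq:static} against cutoffs of $x\cdot\nabla W+W$ gives
\[
\tfrac12\|W\|_v^2+\tfrac12\int W^6+\int VW(x\cdot\nabla W+W)=0.
\]
Equivalently,
\begin{equation}\label{eq:pohozaev}
J(W)=-\frac13\int W^6-\int VW\Big(x\cdot\nabla W+\frac W2\Big),\qquad W\in\Sigma .
\end{equation}

\begin{lem}\label{lem:compact}
If $V_n\to V$ in $Y$ and $W_n\in\Sigma(V_n)$, then a subsequence of $W_n$ converges in $\dot H^1$ to an element of $\Sigma(V)$. In particular $\Sigma(V)$ is compact.
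\end{lem}

\begin{proof}
We have $\|W_n\|_v^2+\|W_n\|_6^6=-\int V_nW_n^2\lesssim\|W_n\|_6^2$, so $W_n$ is bounded. Along a subsequence $W_n\rightharpoonup W\in\Sigma(V)$ and $\int V_nW_n^2\to\int VW^2$. Hence $\|W_n\|_v^2+\|W_n\|_6^6\to\|W\|_v^2+\|W\|_6^6$. Both terms are weakly lower semicontinuous, so $\|W_n\|_v\to\|W\|_v$.
\end{proof}

\begin{lem}\label{lem:sard}
$J$ is constant on each connected subset of $\Sigma$.
\end{lem}

\begin{proof}
Near $W\in\Sigma$, the Lyapunov--Schmidt reduction identifies the critical values of $J$ with those of a $C^\infty$ function on a ball in the finite dimensional space $\ker J''(W)$. By Sard's theorem and compactness, $J(\Sigma)$ has measure zero. The image of a connected set is an interval, hence a point.
\end{proof}

The next lemma is the nonradial form of a result in \cite{JLX}; see also \cite{JLSX2}.

\begin{lem}\label{lem:generic}
Let $\mathcal O$ be the set of $V\in Y$ such that $J_V''(W)$ is invertible for all $W\in\Sigma(V)$. Then $\mathcal O$ is open and dense, and $\Sigma(V)$ is finite for $V\in\mathcal O$.
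\end{lem}

\begin{proof}
Openness and finiteness follow from Lemma \ref{lem:compact} and the inverse function theorem. For density, note that $J_{sV}''(0)$ is invertible outside a discrete set of $s$. So we may assume that $J_V''(0)$ is invertible.

Let $0\ne W\in\Sigma(V)$. By elliptic unique continuation $W$ vanishes on no open set. Thus if $\phi\in\ker J_V''(W)$ and $\int\psi W\phi=0$ for all $\psi\in C_c^\infty$, then $\phi=0$. It follows that the range of $J_V''(W)$ and finitely many functions $\psi W$ span $\dot H^{-1}$. Surjectivity is an open condition. By Lemma \ref{lem:compact} there are therefore $\psi_1,\dots,\psi_N\in C_c^\infty$ such that the map
\[
\R^N\times\dot H^1\ni(a,W)\mapsto J'_{V+\sum a_i\psi_i}(W)
\]
has surjective differential at all its zeros with $|a|$ small. These zeros form a smooth $N$-dimensional manifold. If $a$ is a regular value of its projection to $\R^N$, then $V+\sum a_i\psi_i\in\mathcal O$. Sard's theorem provides arbitrarily small such $a$.
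\end{proof}

We use the following result \cite[Lemma 2.2]{JLX}. It involves no symmetry, and it rests on the global bound of Bahouri and G\'erard \cite{BG}. Let $I$ be a time interval, possibly unbounded. Suppose that the data in $\cH$, a potential $a\in L^{5/4}_tL^{5/2}_x\cap L^1_tL^3_x(I\times\R^3)$ and a source $F\in L^1_tL^2_x(I\times\R^3)$ have norms at most $M$. Then $\Box u+au+u^5=F$ has a unique finite energy solution in $L^5_tL^{10}_x(I\times\R^3)$, and its norm there is at most $C(M)$. Taking $a=\cV$ on bounded intervals gives global existence and uniqueness for \eqref{eq:main}.

\begin{lem}\label{lem:strichartz}
Let $D$ be the set $\{|t-t_0|+|x-x_0|\le r\}$ or the set $\{t\ge t_0,\ |x|\ge r+t-t_0\}$. If a solution of \eqref{eq:main} satisfies $\|u[t_0]\|_\cH\le M$ and $\|1_D\cV u\|_{L^1_tL^2_x}\le1$, then
\[
\|1_Du\|_{L^5_tL^{10}_x}+\|1_Du\|_{L^4_tL^{12}_x}\le C(M).
\]
\end{lem}

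\begin{proof}
Solve $\Box\bar u+\bar u^5=-1_D\cV u$ on $\R^{1+3}$ with $\bar u[t_0]=u[t_0]$. The result just quoted and Strichartz estimates bound $\bar u$ in both norms. By finite speed of propagation, $\bar u=u$ in $D$.
\end{proof}

\section{The Resolution into Multisolitons and Their Stability}\label{sec:main}

Let $u$ be a solution of \eqref{eq:main}. The letter $h$ always denotes a real function on $\R^3$ with Lipschitz constant at most $1$. For $U\in H^1_{\rm loc}(\R^{1+3})$ we use the representative that is continuous in $t$ for almost every $x$, and we put $U_h(y)=U(h(y),y)$. Let $X$ be the space of such $U$ with
\[
\|U\|_X:=\sup_h\|U_h\|_{\dot H^1}<\infty .
\]
Concentration at a point and a scale is measured by
\[
\mu[U](t,x,\lambda):=\lambda^{-3/2}\|U\|_{L^2([t-\lambda,t+\lambda]\times B(x,\lambda))}.
\]
Both quantities respect the scaling $U\mapsto\lambda^{1/2}U(\lambda\,\cdot)$. The properties of $X$ that we need are in Lemmas \ref{lem:X} and \ref{lem:hedberg}.

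Split $G_\pm=G_\pm^{\le r}+G_\pm^{>r}$ according to the size of $|x-y|$ in \eqref{eq:G}. The first part is convolution with a compactly supported finite measure, so it is continuous on $L^1_{\rm loc}$. For the second part, H\"older's inequality on the cone $h(y)=t\pm|x-y|$ gives
\begin{equation}\label{eq:tail}
\big\|G_\pm^{>r}|F|\big\|_{L^\infty}\lesssim r^{-1/2}\sup_h\|F_h\|_{L^{6/5}} .
\end{equation}
When the right side is finite, $G_\pm F\in L^1_{\rm loc}$ and $\Box G_\pm F=F$. Finally, $y\mapsto y-v_jh(y)$ is a bi-Lipschitz bijection, uniformly in $h$. Hence
\begin{equation}\label{eq:Vtrace}
\sup_h\int|V_j(y-v_jh(y))|^{3/2}dy<\infty .
\end{equation}

\subsection{Energy estimates}

Since $\Box u\in L^1_{t,\rm loc}L^2_x$, mollification justifies the local identities
\begin{equation}\label{eq:local}
\begin{aligned}
\partial_te&=\dv(u_t\nabla u)-\cV uu_t,\\
\partial_t(u_t\partial_ku)&=\dv(\partial_ku\nabla u)+\partial_k\cL-\cV u\partial_ku,\\
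\partial_t(uu_t)&=\dv(u\nabla u)+u_t^2-|\nabla u|^2-u^6-\cV u^2 .
\end{aligned}
\end{equation}
For a vector field $b$ and a function $q$ they give
\begin{equation}\label{eq:mult}
\frac d{dt}\int(b\cdot\nabla u+qu)u_t=\int\mathcal B-\int\cV u(b\cdot\nabla u+qu),
\end{equation}
where
\begin{multline*}
\mathcal B=(b_t\cdot\nabla u+q_tu)u_t-\sum_{k,l}\partial_lb_k\,\partial_ku\,\partial_lu-(\dv b)\cL\\
-u\nabla q\cdot\nabla u+q\big(u_t^2-|\nabla u|^2-u^6\big).
\end{multline*}
By Hardy's inequality, \eqref{eq:mult} is valid when $b$ is bounded and Lipschitz, $q$ is continuous, $|q|\lesssim\jb x^{-1}$ and $|\partial q|\lesssim1/d$, locally uniformly in time.

Fix $\delta>0$ and $c_0<1$ so that the balls $B(v_j,2\delta)$ are disjoint and lie in $B(0,c_0)$. For $t>0$ let $B_j=\{x:|z_j|<\delta t\}$. Let $0<\varepsilon<\min(1,\beta-2)$, to be chosen. Set $w=(|z_j|/\delta t)^\varepsilon$ in $B_j$, and $w=1$ outside these balls. Define
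\begin{equation}\label{eq:bq}
q=\frac{w}{\max(t,|x|)},\qquad
b=\begin{cases}v_j+w\,z_j/t&\text{in }B_j,\\ x/\max(t,|x|)&\text{outside }\bigcup_jB_j.\end{cases}
\end{equation}
Both are continuous. Also $|b|\le1$ everywhere, and $|b|\le c_0$ in $B_j$. The inequality $\int|z|^{\varepsilon-2}\phi^2\le4\int|z|^\varepsilon|\nabla\phi|^2$ and a cutoff give
\begin{equation}\label{eq:hardy}
\int_{B_j}w\frac{u^2}{|z_j|^2}\le C_\delta\int_{B_j}w\Big(|\nabla u|^2+\frac{u^2}{t^2}\Big),
\end{equation}
with $C_\delta$ independent of $\varepsilon$.

Choose $\chi_j\in C_c^\infty(B(v_j,\delta))$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $B(v_j,\delta/2)$. Let $\tilde b=\zeta(t)\sum_j\chi_j(x/t)v_j$. Here $\zeta$ is smooth, takes values in $[0,1]$, vanishes near $0$, and equals $1$ for $|t|\ge1$. For $t\ge1$ put
\begin{align*}
I(t)&=\int e+(b\cdot\nabla u+qu)u_t\,dx+\int_{|x|<t}\frac{wu^2}{2t^2}\,dx,\\
K(t)&=I(t)+\kappa\int e+(\tilde b\cdot\nabla u)u_t\,dx+\frac{1+\kappa}2\int\cV u^2dx,\\
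\cD(t)&=\int_{|x|<t}q\Big[\Big(1-\frac{|x|}t\Big)|\partial u|^2+\frac{u^2}{t^2}\Big]dx+\int qu^6dx .
\end{align*}

\begin{prop}\label{prop:energy}
There are $\varepsilon,\kappa,C>0$, independent of $u$, such that for $t\ge1$
\begin{equation}\label{eq:monotone}
I(t)\ge0,\qquad K'(t)\le-\tfrac18\cD(t)+Ct^{-1-\varepsilon}E(t).
\end{equation}
Consequently $\sup_{t\in\R}E(t)<\infty$ and $\int_1^\infty\cD(t)\,dt<\infty$.
\end{prop}

\begin{proof}
\emph{Positivity.} Completing the square and integrating by parts,
\begin{multline*}
2I=\int(u_t+b\cdot\nabla u+qu)^2+|\nabla u|^2-(b\cdot\nabla u)^2+\frac{u^6}3\\
+\int\Big(\dv(qb)-q^2+\frac w{t^2}1_{|x|<t}\Big)u^2 .
\end{multline*}
The coefficient of $u^2$ is $0$ for $|x|>t$. It is $3/t^2$ for $|x|<t$ outside the balls. In $B_j$ we have $\dv(qb)=t^{-1}v_j\cdot\nabla w+(3+2\varepsilon)w^2t^{-2}$, so the coefficient is at least $wt^{-2}-\varepsilon w|z_j|^{-2}$. There we also have $|\nabla u|^2-(b\cdot\nabla u)^2\ge(1-c_0^2)w|\nabla u|^2$. By \eqref{eq:hardy}, $I\ge0$ for small $\varepsilon$.

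\emph{Monotonicity.} We compute $\mathcal B$ for the choice \eqref{eq:bq}. For $r=|x|>t$,
\[
\mathcal B=-\frac1r\Big(|\nabla u|^2-u_r^2+\frac23u^6\Big)+\frac{uu_r}{r^2},\qquad \int_{r>t}\frac{uu_r}{r^2}\,dx=-\frac1{2t^2}\int_{r=t}u^2dS .
\]
For $|x|<t$, the terms of $\mathcal B$ in which $w$ is not differentiated add up to
\[
-\frac wt\Big(\frac12|\partial u|^2+\frac{x\cdot\nabla u}{t}u_t+\frac12u^6\Big)-\frac{wuu_t}{t^2}.
\]
The surface term and the term $-wuu_t/t^2$ are cancelled by
\[
\frac d{dt}\int_{|x|<t}\frac{wu^2}{2t^2}=\frac1{2t^2}\int_{r=t}u^2dS+\int_{|x|<t}\frac{wuu_t}{t^2}-\frac{wu^2}{t^3}+\frac{w_tu^2}{2t^2}.
\]
Thus the terms without $\partial w$ contribute at most $-\frac12\cD$. In $B_j$ we have $|\partial w|\le3\varepsilon w/|z_j|$. By \eqref{eq:hardy}, the terms containing $\partial w$ contribute at most
\[
C\varepsilon\sum_j\int_{B_j}\frac wt\Big(e+\frac{u^2}{|z_j|^2}\Big)\le C'\varepsilon\cD ,
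\]
where $C'$ depends only on $\delta$ and $c_0$. Fix $\varepsilon$ so small that also $C'\varepsilon\le\frac14$.

Next, $E'=-\int\cV uu_t$, and $\frac d{dt}\frac12\int V_ju^2=\int V_ju(u_t+v_j\cdot\nabla u)$. Therefore
\[
\frac d{dt}\Big(I+\frac12\int\cV u^2\Big)\le-\frac14\cD-\sum_j\int V_ju\big((b-v_j)\cdot\nabla u+qu\big).
\]
On all of $\R^3$ we have $|b-v_j|\lesssim(|z_j|/t)^{1+\varepsilon}$ and $q\lesssim t^{-1}(|z_j|/t)^\varepsilon$. Since $\varepsilon<\beta-2$, we have $|x|^{1+\varepsilon}V_j\in L^3$ and $|x|^\varepsilon V_j\in L^{3/2}$. The last sum is thus $O(t^{-1-\varepsilon}E)$.

For the remaining part of $K$ put
\[
\rho=e+(\tilde b\cdot\nabla u)u_t+\tfrac12\cV u^2,\qquad
\mathbf p=(u_t+\tilde b\cdot\nabla u)\nabla u+\cL\tilde b-\tfrac12\sum_jV_ju^2v_j .
\]
By \eqref{eq:local},
\begin{equation}\label{eq:div}
\partial_t\rho-\dv\mathbf p=O(|\partial\tilde b|\,e)-\sum_jV_ju\,(\tilde b-v_j)\cdot\nabla u .
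\end{equation}
For $t\ge1$, $\partial\tilde b$ is $O(1/t)$ and is supported in the shells $\delta t/2\le|z_j|\le\delta t$, where $w\ge\frac12$. Also $\|V_j\|_{L^3(|x|\ge\delta t/2)}\lesssim t^{1-\beta}$. So the right side of \eqref{eq:div} is $O(\cD+t^{1-\beta}E)$ in $L^1_x$. This proves \eqref{eq:monotone} for small $\kappa$.

\emph{Conclusion.} We have $K\ge\kappa(1-c_0)E-CE^{1/3}\ge cE-C$. Gronwall's inequality bounds $K$ and $E$ for $t\ge1$, and then $\cD$ is integrable. Time reversal replaces $v_j$ by $-v_j$ and gives the same bounds for $t\le-1$.
\end{proof}

\begin{prop}\label{prop:flux}
We have $u\in X$ and $\sup_h\|f_h\|_{L^{6/5}}<\infty$.
\end{prop}

\begin{proof}
For $|\ell|,|n|\le1$ the expression
\[
T(\ell,n)=(u_t+\ell\cdot\nabla u)(u_t+n\cdot\nabla u)-(1-\ell\cdot n)\cL
\]
is nonnegative; this is the dominant energy condition. It is affine in $\ell$, and $|\tilde b|\le c_0$. Hence
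\[
T(\tilde b,n)\ge(1-c_0)T(0,n)\ge(1-c_0)\big(\tfrac12|\nabla u+nu_t|^2+\tfrac16u^6\big).
\]
Now $\rho+n\cdot\mathbf p=T(\tilde b,n)+\frac12\sum_j(1-n\cdot v_j)V_ju^2$. By Young's inequality,
\begin{equation}\label{eq:dec}
\rho+n\cdot\mathbf p\ge c\big(|\nabla u+nu_t|^2+u^6\big)-C\sum_j|V_j(z_j)|^{3/2}.
\end{equation}

By Proposition \ref{prop:energy} and its time reverse, $\rho,\mathbf p\in L^\infty_tL^1_x$, and the right side of \eqref{eq:div} is in $L^1(\R^{1+3})$. Let $Z$ be smooth and increase from $0$ to $1$. Multiply \eqref{eq:div} by $Z(t-h(x))$ and integrate over $|t|\le T$. This bounds $\iint_{|t|\le T}Z'(t-h)(\rho+\nabla h\cdot\mathbf p)$ independently of $T$, $Z$ and $h$. Using \eqref{eq:dec} and \eqref{eq:Vtrace}, and letting $T\to\infty$, we get
\[
\int Z'(s)\big(\|\nabla u_{h+s}\|_2^2+\|u_{h+s}\|_6^6\big)ds\le C .
\]
The map $s\mapsto u_{h+s}$ is continuous into $L^2_{\rm loc}$. Letting $Z'$ concentrate at $0$ gives $\|u_h\|_{\dot H^1}\le C$. The bound on $f_h$ follows from \eqref{eq:Vtrace} and H\"older's inequality.
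\end{proof}

\subsection{Radiation and limiting solutions}

\begin{lem}\label{lem:rad}
There are free waves $u_\pm$ such that $S(-t)u[t]\rightharpoonup u_\pm[0]$ in $\cH$ as $t\to\pm\infty$, and $u=u_\pm+G_\pm f$ on $\R^{1+3}$.
\end{lem}

\begin{proof}
Let $u^T$ be the free wave with $u^T[T]=u[T]$. For $t\le T$, Duhamel's formula reads $u=u^T+G_+(1_{t\le T}f)$. By \eqref{eq:tail} and Proposition \ref{prop:flux}, $G_+(1_{t>T}f)\to0$ locally uniformly as $T\to\infty$. So $u^T\to u-G_+f$ in distributions. The data $u^T[0]=S(-T)u[T]$ are bounded in $\cH$, and each weak limit point generates the free wave $u-G_+f$. Hence they converge weakly. The other sign is symmetric.
\end{proof}

Given $t_n\to\infty$, $x_n\in\R^3$ and $\lambda_n>0$, set
\begin{equation}\label{eq:rescale}
\begin{aligned}
u_n(t,x)&=\lambda_n^{1/2}u(t_n+\lambda_nt,x_n+\lambda_nx),\\
\cV_n(t,x)&=\lambda_n^{2}\cV(t_n+\lambda_nt,x_n+\lambda_nx).
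\end{aligned}
\end{equation}

\begin{lem}\label{lem:limit}
Suppose $\cV_n\to\cV_\infty$ almost everywhere, where $\cV_\infty$ is $0$ or $V_j(z_j)$. Then along a subsequence $u_n\to U$ in $L^2_{\rm loc}$, where $U\in X$ and
\[
U=G_+(-\cV_\infty U-U^5)=G_-(-\cV_\infty U-U^5).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:X} we may assume that $u_n\to U\in X$ in $L^5_{\rm loc}$. Since $\cV_n$ is bounded in $L^\infty_tL^{3/2}_x$, it converges in $L^{4/3}_{\rm loc}$. Thus $f_n=-\cV_nu_n-u_n^5$ converges in $L^1_{\rm loc}$ to $f_\infty=-\cV_\infty U-U^5$.

The quantity $\sup_h\|(f_n)_h\|_{6/5}$ does not depend on $n$, and the same quantity for $f_\infty$ is finite. By \eqref{eq:tail}, $G_\pm f_n\to G_\pm f_\infty$ in $L^1_{\rm loc}$.

The free waves $u_\pm$ lie in the scale invariant space $L^8(\R^{1+3})$. Approximating them there by functions in $C_c$ and using $t_n\to\infty$, we see that their rescalings tend to $0$ in $L^1_{\rm loc}$. Now pass to the limit in Lemma \ref{lem:rad}.
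\end{proof}

\subsection{Rigidity}

We call $U\in X$ \emph{tight} if
\[
\lim_{R\to\infty}\ \sup\big\{\mu[U](t,x,\lambda):\ |x|\ge R\ \text{ or }\ \lambda\le1/R\big\}=0 ,
\]
where the supremum runs over all $t\in\R$.

\begin{thm}\label{thm:rigid}
Let $V\in Y$, let $U\in X$ be tight, and put $f_U=-V(x)U-U^5$. If $U=G_+f_U=G_-f_U$, then $U$ does not depend on $t$.
\end{thm}

\begin{proof}
\emph{Step 1: a small potential.} Let $M=\|U\|_X$ and $0<\eta<1$. Take $R\ge1$ so large that the supremum in the definition of tightness is at most $\eta$. By Lemma \ref{lem:hedberg}, for each $h$ there is $g\ge0$ with
\[
|U_h(y)|\le g(y)+C_MR^{1/2}1_{|y|<R},\qquad\|g\|_6\le C_M\eta^{1/3}.
\]
Let $\mathcal S=\{|x|\ge R\}\cup\{|U|\ge2C_MR^{1/2}\}$ and $A=U^41_{\mathcal S}+|V|1_{|x|\ge R}$. Then $(|U|1_{\mathcal S})_h\le2g$. For every $a\in\R^3$, Hardy's inequality gives
\[
\int\frac{(U^41_{\mathcal S})_h}{|y-a|}\,dy\le\Big\|\frac{U_h}{|y-a|}\Big\|_2\|2g\|_6^3\lesssim_M\eta .
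\]
The same integral of $|V|1_{|y|\ge R}$ tends to $0$ as $R\to\infty$, uniformly in $a$, because $\beta>2$. Choosing first $\eta$ and then $R$, we arrange that
\begin{equation}\label{eq:kato}
\sup_{h,a}\int\frac{A_h(y)}{|y-a|}\,dy\le\frac1{10}.
\end{equation}
In particular $G_\pm A\le\frac1{10}$. Now $|f_U|\le A|U|+C(1+|U|)1_{|x|<R}$. Estimating the last term by H\"older's inequality on cones, we obtain
\begin{equation}\label{eq:pointwise}
|U|\le G_-(A|U|)+C_0\jb x^{-1}.
\end{equation}

\emph{Step 2: $U$ is bounded.} Since $A|U|\le|U|^5+|VU|$, estimates \eqref{eq:tail} and \eqref{eq:pointwise} give $|U|\le C_1+G_-^{\le1}(A|U|)$. Put $k=(|U|-2C_1)_+$. From $|U|\le k+2C_1$ and $G_-A\le\frac1{10}$ we get $k\le G_-^{\le1}(Ak)$.

Let $\omega=\exp(-|t|-|x|)$. The integral $\iint\omega Ak$ is finite because $Ak\in L^\infty_tL^{6/5}_x$. By Fubini's theorem,
\[
\iint\omega Ak\le\iint\omega A\,G_-^{\le1}(Ak)=\iint Ak\,G_+^{\le1}(\omega A)\le\frac{\exp(2)}{10}\iint\omega Ak .
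\]
Hence $Ak=0$, and then $k=0$.

\emph{Step 3: decay.} Consider the positive operator $\mathcal T\phi=G_-(A\phi)$. We have $\mathcal T1\le\frac1{10}$. From \eqref{eq:kato} and
\[
\frac{|x|}{|x-y|\,|y|}\le\frac1{|x-y|}+\frac1{|y|}
\]
we also have $\mathcal T|x|^{-1}\le\frac15|x|^{-1}$. Iterating \eqref{eq:pointwise} gives $|U|\le10^{-n}\|U\|_\infty+2C_0|x|^{-1}$ for every $n$. Thus $|U|\lesssim\jb x^{-1}$.

\emph{Step 4: stationarity.} Fix $\tau\in\R$. Let $\psi=U(\cdot+\tau,\cdot)-U$ and $F=f_U(\cdot+\tau,\cdot)-f_U$. Then $\psi=G_+F=G_-F$, and
\[
|\psi|\lesssim\jb x^{-1},\qquad|F|\lesssim\jb x^{-\min(\beta,4)}|\psi|,\qquad\Big|\int_{-T}^TF\,dt\Big|\le2|\tau|\,\|f_U\|_\infty .
\]
By Theorem \ref{thm:liouville}, $\psi=0$.
\end{proof}

\subsection{Absence of concentration}

We now show that at late times $u$ can concentrate only at unit scale and near a potential.

\begin{prop}\label{prop:nobubble}
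Let $t_n\to\infty$ and $d_n=d(t_n,x_n)$. If $d_n+\lambda_n^{-1}\to\infty$, then $\mu[u](t_n,x_n,\lambda_n)\to0$.
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. We may assume that either $\lambda_n/\jb{d_n}\to0$ or $\jb{d_n}\lesssim\lambda_n$. In the second situation the hypothesis forces $\lambda_n\to\infty$. This leaves three cases. We use the notation \eqref{eq:rescale}.

\emph{Case 1: $\lambda_n/\jb{d_n}\to0$.} On each compact set, $|\cV_n|\lesssim\lambda_n^2\jb{d_n}^{-\beta}\to0$. Lemma \ref{lem:limit} gives a limit with $U=-G_+(U^5)$. For each $r$ and all large $n$, Lemma \ref{lem:strichartz} bounds $u_n$ in $L^5_tL^{10}_x(\{|t|+|x|\le r\})$ by a constant independent of $r$. So $U\in L^5_tL^{10}_x(\R^{1+3})$.

The function $N(T)=\|U\|_{L^5_tL^{10}_x(t>T)}$ is continuous and tends to $0$ as $T\to\infty$. By Strichartz estimates, $N\le CN^5$. Hence $N\equiv0$, and $\mu[u](t_n,x_n,\lambda_n)\to\mu[U](0,0,1)=0$.

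Since the sequence was arbitrary, we have proved the following. For each $\eta>0$ there are $\eta',T>0$ such that
\begin{equation}\label{eq:case1}
\mu[u](t,x,\lambda)\le\eta\qquad\text{if }t\ge T\text{ and }\lambda\le\eta'\jb{d(t,x)} .
\end{equation}

\emph{Case 2: $d_n+t_n\lesssim\lambda_n$.} Here $\mu[u](t_n,x_n,\lambda_n)\lesssim\mu[u](0,0,C\lambda_n)$. It suffices to show that $u^\lambda=\lambda^{1/2}u(\lambda\,\cdot)$ tends to $0$ in $L^2_{\rm loc}$ as $\lambda\to\infty$. Let $\mathcal C$ be a compact subset of $\{t>0,\ d>0\}$. Since $q$ is homogeneous of degree $-1$ and $\cD$ is integrable,
\[
\iint_{\mathcal C}(u^\lambda)^6\lesssim\iint_{\lambda\mathcal C}qu^6\to0 .
\]
The same holds for $t<0$ by time reversal. As $u^\lambda$ is bounded in $L^\infty_tL^6_x$, the claim follows.

\emph{Case 3: $d_n\lesssim\lambda_n$, $\lambda_n\to\infty$ and $\lambda_n/t_n\to0$.} After enlarging $\lambda_n$ by a constant factor, we may assume that $x_n=v_jt_n$ for a fixed $j$. Then $\cV_n\to0$ locally uniformly off the line $x=v_jt$. Lemma \ref{lem:limit} gives a limit $U\in X$ with $U=-G_\pm(U^5)$. We must show that $U=0$.

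Off the line, $U$ is locally in $L^5_tL^{10}_x$ by Lemma \ref{lem:strichartz}. So the first two identities in \eqref{eq:local} hold there for $U$, with $\cV=0$. Together they say that the stress-energy tensor is divergence free, which is a Lorentz invariant statement. The third identity holds everywhere, because $U$ is a weak solution in $H^1_{\rm loc}\cap L^6_{\rm loc}$.

Pass to the rest frame of $v_j$ and keep the notation $U,t,x$. The line becomes the axis $x=0$. We still have $U\in X$, by Lemma \ref{lem:X}. We still have $U=-G_\pm(U^5)$, since $G_\pm$ commute with boosts. Passing to the limit in \eqref{eq:case1} and changing frame gives
\begin{equation}\label{eq:far}
\mu[U](t,x,\lambda)\to0\quad\text{uniformly as }\lambda/|x|\to0 .
\end{equation}

We apply the Morawetz multiplier $b=\nabla a$, $q=\frac12\Delta a$, where $a=(R^2+|x|^2)^{1/2}$. The field $\nabla a$ vanishes linearly on the axis. Cutting it off in $|x|<r$ therefore produces an error $O\big(R^{-1}\iint_{|x|<r}|\partial U|^2+U^6\big)$ on each bounded time interval. This error tends to $0$ with $r$. Hence, in the sense of distributions,
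\[
\frac d{dt}\int\Big(\nabla a\cdot\nabla U+\frac{\Delta a}2U\Big)U_t=-\int\nabla^2a(\nabla U,\nabla U)+\frac14\int\Delta^2a\,U^2-\frac13\int\Delta a\,U^6 .
\]
Here $\nabla^2a\ge0$, $\Delta^2a\le0$ and $2/a\le\Delta a\le3/a$. The integral on the left is $O(\|U\|_X^2)$, uniformly in $R$. Letting $R\to0$ we get
\begin{equation}\label{eq:morawetz}
\iint_{\R^{1+3}}\frac{U^6}{|x|}\,dx\,dt<\infty .
\end{equation}

If $|x|\le C\lambda$ and $0<\eta<1$, H\"older's inequality gives
\[
\mu[U](t,x,\lambda)^2\lesssim_C\eta^2\|U\|^2_{L^\infty_tL^6_x}+\Big(\iint_{\eta\lambda\le|y|\le(C+1)\lambda}\frac{U^6}{|y|}\,dy\,ds\Big)^{1/3}.
\]
By \eqref{eq:morawetz}, $\mu[U]\to0$ uniformly in this range as $\lambda\to0$ or $\lambda\to\infty$. Together with \eqref{eq:far}, this shows that $U$ is tight. By Theorem \ref{thm:rigid} with $V=0$, $U$ is independent of time. Then \eqref{eq:morawetz} forces $U=0$.
\end{proof}

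Apply Lemma \ref{lem:hedberg} with $h$ constant. By the proposition, for each $\eta>0$ there is $R$ such that for $t\ge R$
\begin{equation}\label{eq:L6}
|u(t,x)|\le g_t(x)+CR^{1/2}1_{d(t,x)<R},\qquad\|g_t\|_6\le\eta .
\end{equation}

\begin{cor}\label{cor:weak}
Every sequence $t_n\to\infty$ has a subsequence with the following property. For some $\bW\in\prod_j\Sigma_j$, the remainder $(r_n,\dot r_n):=u[t_n]-\bW[t_n]$ satisfies
\[
(r_n,\dot r_n)(\cdot+v_jt_n)\rightharpoonup0\ \text{ in }\cH\ \text{ for every }j,\qquad\|r_n\|_6\to0 .
\]
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:limit} with $x_n=v_jt_n$, $\lambda_n=1$ and $\cV_\infty=V_j(z_j)$. In the rest frame of $v_j$ the potential is static and lies in $Y$, and the limit $U$ is tight by Proposition \ref{prop:nobubble}. Theorem \ref{thm:rigid} gives $U=W_j(x-v_jt)$ with $W_j\in\Sigma_j$.

The maps $t\mapsto u_n[t]$ are bounded in $\cH$, and their derivatives are bounded in $L^2\times\dot H^{-1}$. So $u_n[0]\rightharpoonup U[0]$. Doing this for each $j$ gives the weak convergence.

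By Rellich's theorem, $r_n(\cdot+v_jt_n)\to0$ in $L^2_{\rm loc}$. By \eqref{eq:L6},
\[
(|r_n|-g_{t_n})_+\le CR^{1/2}1_{d<R}+\sum_j|W_j(\cdot-v_jt_n)| .
\]
Dominated convergence around each center gives $\limsup\|r_n\|_6\le\eta$, for every $\eta>0$.
\end{proof}

\subsection{Convergence in the energy space}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Boundedness is contained in Proposition \ref{prop:energy}. Let $u_+$ be given by Lemma \ref{lem:rad}. Let $\Omega_j$ be the set of weak limit points in $\dot H^1$ of $u(t,\cdot+v_jt)$ as $t\to\infty$. This curve is bounded and continuous, so $\Omega_j$ is nonempty, weakly compact and weakly connected. By Corollary \ref{cor:weak}, $\Omega_j\subset\Sigma_j$. The weak and strong topologies agree on the compact set $\Sigma_j$. So $\Omega_j$ is compact and connected, and by Lemma \ref{lem:sard} $J_j$ takes a single value $J_j^*$ on it.

\emph{Step 1: the energy near a potential.} Write $\chi_j$ for $\chi_j(x/t)$, and set
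\[
E_j(t)=\int\chi_j\big(e+(v_j\cdot\nabla u)u_t\big)+\frac12\int V_ju^2,\qquad P_j(t)=\int\chi_j(z_j\cdot\nabla u+u)u_t .
\]
We claim that
\begin{equation}\label{eq:Ej}
E_j(t)\to J_j^*\qquad\text{as }t\to\infty .
\end{equation}
Since $\|\chi_j\cV-V_j(z_j)\|_3\lesssim t^{1-\beta}$, the identities \eqref{eq:local} give $E_j'=O(\cD+t^{1-\beta})$. So $E_j$ has a limit $E_j^*$.

Next use \eqref{eq:mult} with the multipliers $\chi_jz_j$ and $\chi_j$. The terms of $\mathcal B$ in which $\chi_j$ is not differentiated add up to $-\chi_j\big(e+(v_j\cdot\nabla u)u_t+\frac13u^6\big)$. The others contribute $O(t\cD)$. Replacing $\chi_j\cV$ by $V_j$ costs $O(t^{2-\beta})$. Thus
\begin{gather*}
P_j'=-E_j+N_j+O(t\cD+t^{2-\beta}),\\
N_j:=-\frac13\int\chi_ju^6-\int V_ju\Big(z_j\cdot\nabla u+\frac u2\Big).
\end{gather*}
Along any sequence as in Corollary \ref{cor:weak}, $N_j$ converges to the right side of \eqref{eq:pohozaev} evaluated at $W_j\in\Omega_j$. Here we use $|x|V_j\in L^3$. Hence $N_j(t)\to J_j^*$.

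Since $\cD$ is integrable, $T^{-1}\int_1^Tt\cD\,dt\to0$. Therefore $P_j(T)/T\to J_j^*-E_j^*$. On the other hand $(|z_j|/t)^2\le w$ in $B_j$, so \eqref{eq:hardy} gives $|P_j(t)|/t\lesssim(t\cD(t))^{1/2}$. As $\liminf_{t\to\infty} t\cD(t)=0$, we obtain \eqref{eq:Ej}.

\emph{Step 2: the energy between the potentials.} Let $\chi\ge0$ be smooth, with compact support in $B(0,1)\setminus\{v_1,\dots,v_m\}$. The derivative of $\int\chi(x/t)e\,dx$ is $O(\cD+t^{1-\beta})$, so this integral has a limit. The integral itself is $O(t\cD)$. Hence
\begin{equation}\label{eq:middle}
\int\chi(x/t)\,e\,dx\to0 .
\end{equation}

Take $t_n$, $\bW$ and $(r_n,\dot r_n)$ as in Corollary \ref{cor:weak}. Expanding $E_j$ and using both convergences in that corollary,
\[
E_j(t_n)=J_j(W_j)+\int\chi_j\Big(\frac{|\nabla r_n|^2+\dot r_n^2}{2}+(v_j\cdot\nabla r_n)\dot r_n\Big)+o(1).
\]
Since $J_j(W_j)=J_j^*$ and $|v_j|<1$, \eqref{eq:Ej} gives $\int\chi_j(|\nabla r_n|^2+\dot r_n^2)\to0$. Together with \eqref{eq:middle}, this yields
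\[
\int_{|x|\le ct_n}|\nabla r_n|^2+\dot r_n^2\,dx\to0\qquad\text{for every }c<1 .
\]

Fix $c_0<c_1<c_2<1$. Let $\theta$ be smooth, with $\theta(y)=0$ for $|y|\le c_1$ and $\theta(y)=1$ for $|y|\ge c_2$. Put $\tilde u=\theta(x/t)u$. The energy of $\bW[t]$ in $|x|\ge c_1t$ tends to $0$. By H\"older's inequality and \eqref{eq:middle}, so does the $L^2$ norm of $|\partial u|+|u|/t$ on $c_1t\le|x|\le c_2t$. We conclude that
\begin{equation}\label{eq:inner}
\big\|u[t_n]-\bW[t_n]-\tilde u[t_n]\big\|_\cH\to0 .
\end{equation}

\emph{Step 3: the radiation.} It remains to show that
\begin{equation}\label{eq:outer}
\big\|\tilde u[T]-u_+[T]\big\|_\cH\to0\qquad\text{as }T\to\infty .
\end{equation}
Let $\Gamma_T=\{t\ge T,\ |x|\ge c_0T+t-T\}$. On this set $d\ge2\delta t$, so $\|1_{\Gamma_T}\cV u\|_{L^1_tL^2_x}\lesssim T^{2-\beta}$. By Lemma \ref{lem:strichartz}, $1_{\Gamma_T}u$ is bounded in $L^4_tL^{12}_x$ for large $T$. By \eqref{eq:L6}, it tends to $0$ in $L^\infty_tL^6_x$. By interpolation it tends to $0$ in $L^5_tL^{10}_x$. Hence
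\begin{equation}\label{eq:Gamma}
\|1_{\Gamma_T}f\|_{L^1_tL^2_x}\to0 .
\end{equation}

For $T\le t\le(1+c_1-c_0)T$, the support of $\tilde u$ lies in $\Gamma_T$. Moreover, \eqref{eq:middle} gives $\|\Box\tilde u-\theta(x/t)f\|_{L^2_x}=o(1/t)$. Fix $a=(1-c_2)/3$, and cover $[aT,T]$ by a bounded number of such intervals. We get $\|\Box\tilde u\|_{L^1([aT,T];L^2)}\to0$, so
\begin{equation}\label{eq:slow}
S(-T)\tilde u[T]=S(-aT)\tilde u[aT]+o(1)\quad\text{in }\cH .
\end{equation}

The energy inequality outside a cone gives
\[
\int_{|x|\ge3t/2}e(t)\,dx\le\int_{|x|\ge t/2}e(0)\,dx+Ct^{2-\beta}\to0 .
\]
So, up to $o(1)$ in $\cH$, the pair $\tilde u[t]$ is supported in $|x|\le2t$, and $S(-t)\tilde u[t]$ is supported in $|x|\le3t$. We use this at $t=aT$ in \eqref{eq:slow}, and we also truncate $u_+[0]$. This produces free waves $\phi_T$ of bounded energy such that
\[
\tilde u[T]-u_+[T]=\phi_T[T]+o(1),\qquad\operatorname{supp}\phi_T[0]\subset\{|x|\le(1-c_2)T\}.
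\]

By the strong Huygens principle, for $t\ge T$ the wave $\phi_T$ is supported in $|x|\ge c_2T+t-T$. This region lies in $\Gamma_T$, and $\tilde u=u$ on it. The function $t\mapsto\langle u[t]-u_+[t],\phi_T[t]\rangle_\cH$ has derivative $\int f\,\partial_t\phi_T\,dx$. By Lemma \ref{lem:rad} it tends to $0$ as $t\to\infty$. Therefore
\[
\|\phi_T[T]\|_\cH^2+o(1)=\big\langle u[T]-u_+[T],\phi_T[T]\big\rangle_\cH=-\iint_{\Gamma_T}f\,\partial_t\phi_T .
\]
The right side tends to $0$ by \eqref{eq:Gamma}. This proves \eqref{eq:outer}.

Every sequence of times tending to infinity has a subsequence satisfying \eqref{eq:inner} with $\bW\in\prod_j\Omega_j$. Hence \eqref{eq:resolution} holds. The statement as $t\to-\infty$ follows by time reversal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\mathcal O_j$ be the set in Lemma \ref{lem:generic} for $v=v_j$. Then $\Sigma_j$ is finite, so the connected set $\Omega_j$ in Theorem \ref{thm:main} is a point.
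\end{proof}

\subsection{Stable solitons}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Take $\eta$ so small that, in the ball of radius $2\eta$ about $W_j$, the state $W_j$ minimizes $J_j$ and is its only critical point. Then it is the only minimizer in the closed ball of radius $\eta$. It suffices to prove the bound on $\sup_{t\ge t_0}\|u[t]-\bW[t]\|_\cH$. That bound forces $\Omega_j=\{W_j\}$, and Theorem \ref{thm:main} then gives \eqref{eq:scatter}.

Suppose the bound fails for every choice of $\eta'$ and $T$. Then there are solutions $u^n$ and times $s_n>t_n\to\infty$ such that $\|u^n[t]-\bW[t]\|_\cH$ tends to $0$ at $t=t_n$, is at most $\eta$ on $[t_n,s_n]$, and equals $\eta$ at $t=s_n$. Let $K_n$ be the functional $K$ for $u^n$. By \eqref{eq:monotone}, $K_n(s_n)\le K_n(t_n)+o(1)$.

Along a subsequence, $u^n[s_n](\cdot+v_js_n)\rightharpoonup(\phi_j,\psi_j)$ for each $j$, and $\|\phi_j-W_j\|_{\dot H^1}\le\eta$. Put $\mathbf r_n=u^n[s_n]-\sum_j(\phi_j,\psi_j)(\cdot-v_js_n)$.

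Seen from the $j$-th center, $b$ and $\tilde b$ converge pointwise and boundedly to $v_j$. Also $q$ and $t^{-1}1_{|x|<t}$ are at most $\min(1/t,2/|z_j|)$. We expand $K_n(s_n)$, using weak convergence and Hardy's inequality for the quadratic terms, and the Brezis--Lieb lemma for the sextic term. The part that involves only $\mathbf r_n$ is at least $c\|\mathbf r_n\|_\cH^2+o(1)$, because $I\ge0$ for all data and the potential term tends to $0$. Thus
\[
K_n(s_n)\ge(1+\kappa)\sum_j\Big(J_j(\phi_j)+\frac12\|\psi_j+v_j\cdot\nabla\phi_j\|_2^2\Big)+c\|\mathbf r_n\|_\cH^2+o(1).
\]
The same expansion at $t_n$ gives $K_n(t_n)\to(1+\kappa)\sum_jJ_j(W_j)$. It follows that $\phi_j=W_j$, $\psi_j=-v_j\cdot\nabla W_j$ and $\mathbf r_n\to0$. This contradicts the choice of $s_n$.
\end{proof}

\section{Appendix: Linear Theory}

\subsection{Traces}

Let $U\in H^1_{\rm loc}(\R^{1+3})$ and $Q=[h(y)-\lambda,h(y)+\lambda]\times B(y,\lambda)$. The graph of $h$ over $B(y,\lambda)$ lies in $Q$. The fundamental theorem of calculus in $t$ gives
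\begin{equation}\label{eq:trace}
\int_{B(y,\lambda)}U_h^2\le\frac1{2\lambda}\|U\|_{L^2(Q)}^2+2\|U\|_{L^2(Q)}\|U_t\|_{L^2(Q)} .
\end{equation}
In particular $U_h$ is the usual Sobolev trace.

\begin{lem}\label{lem:X}
The space $X$ has the following properties.
\begin{enumerate}
\item Its norm is invariant under translations, rotations and the scaling $U\mapsto\lambda^{1/2}U(\lambda\,\cdot)$. Each boost is bounded on $X$.
\item $\|U\|_{L^\infty_tL^6_x}+\|\partial U\|_{L^\infty_tL^2_x}\lesssim\|U\|_X$.
\item A bounded sequence in $X$ has a subsequence that converges in $L^p_{\rm loc}$, for all $p<6$, to an element of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only boosts need an argument. On the graph of $h$, the coordinate $x'$ in \eqref{eq:boost} is an invertible linear function of $y-vh(y)$. It is therefore a bi-Lipschitz bijection of $\R^3$ as a function of $y$, uniformly in $h$. A boost preserves the property that no two points are timelike separated. So the image of the graph is again the graph of a $1$-Lipschitz function, and the $\dot H^1$ norms of the two traces are comparable.

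(2) Constant $h$ controls $U$ and $\nabla U$. Let $\vartheta(y_1)$ be a sawtooth function with slopes $\pm1$ and $|\vartheta|\le\eta$. Take $h=s\pm\vartheta$, and integrate over $s\in[t_1-\eta,t_2+\eta]$. This gives
\[
\int_{t_1}^{t_2}\!\!\int|\partial_1U\pm\vartheta'U_t|^2\,dy\,dt\le(t_2-t_1+2\eta)\|U\|_X^2 .
\]
Adding the two inequalities and letting $\eta\to0$ yields $\|U_t\|_{L^\infty_tL^2_x}\le\|U\|_X$.

(3) The convergence follows from (2) and Rellich's theorem. By \eqref{eq:trace} each trace converges in $L^2_{\rm loc}$, so the limit lies in $X$.
\end{proof}

The next lemma is a pointwise form of the refined Sobolev inequality. The proof follows Hedberg's method \cite{He}.

\begin{lem}\label{lem:hedberg}
Let $\|U\|_X\le M$ and $0<\eta\le1$. For each $h$ there is $g\ge0$, with $\|g\|_6\le C_M\eta^{1/3}$, such that the following holds for almost every $y$ and all $\lambda_0\in(0,\infty]$. If $\mu[U](h(y),y,\lambda)\le\eta$ for all $\lambda\le\lambda_0$, then
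\[
|U_h(y)|\le g(y)+C_M\lambda_0^{-1/2}.
\]
\end{lem}

\begin{proof}
We may assume $U_h\ne0$. Let $\mathcal M>0$ be the maximal function of $|\nabla U_h|$, so that $\|\mathcal M\|_2\lesssim M$. For $\lambda\le\lambda_0$, \eqref{eq:trace} and Lemma \ref{lem:X}(2) give $\int_{B(y,\lambda)}U_h^2\lesssim_M\eta\lambda^2$. At a Lebesgue point, $U_h(y)$ differs from its mean over $B(y,\lambda)$ by at most $C\lambda\mathcal M(y)$. Hence
\[
|U_h(y)|\lesssim_M\lambda\mathcal M(y)+\eta^{1/2}\lambda^{-1/2}.
\]
Choose $\lambda=\min(\lambda_0,\eta^{1/3}\mathcal M(y)^{-2/3})$, and take for $g$ a multiple of $(\eta\mathcal M)^{1/3}$.
\end{proof}

\subsection{Non-radiating sources}

We say that a bounded function $F$ has \emph{mean zero} if $T^{-1}\int_{-T}^TF(t,y)\,dt\to0$ as $T\to\infty$, for almost every $y$.

\begin{lem}\label{lem:division}
Let $p>3$ with $p\notin\mathbb Z$. Suppose that $|F(t,y)|\le\jb y^{-p}$, that $F$ has mean zero, and that $G_+F=G_-F$. Then $|G_\pm F(t,x)|\le C_p|x|^{2-p}$ almost everywhere.
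\end{lem}

\begin{proof}
Mollification in $t$ preserves the hypotheses and commutes with $G_\pm$. So we may assume that $F$ is smooth in $t$, with every time derivative $O(\jb y^{-p})$. Then $G_\pm F$ are continuous. The derivative bounds will be used only qualitatively.

\emph{Step 1: the radiation field vanishes.} For $\omega\in S^2$ let
\[
\mathcal R(s,\omega)=\int F(s+\omega\cdot y,y)\,dy .
\]
We have $|r\omega-y|=r-\omega\cdot y+o(1)$ for bounded $y$, and $\int_{|y|>R}r|r\omega-y|^{-1}\jb y^{-p}dy\lesssim R^{3-p}+r^{3-p}$. Hence, as $r\to\infty$ and uniformly in $t$,
\[
4\pi r\,G_\pm F(t,r\omega)=\mathcal R(t\pm r,\mp\omega)+o(1).
\]
Taking $t=r+s$ gives $\mathcal R(s,\omega)=\lim_{r\to\infty}\mathcal R(s+2r,-\omega)$, which does not depend on $s$. By dominated convergence $\mathcal R(\cdot,\omega)$ has mean zero. So $\mathcal R\equiv0$.

\emph{Step 2: the multipole moments vanish.} Let $L$ be the integer with $L<p-3<L+1$. Let $H$ be a homogeneous harmonic polynomial of degree $l\le L$. Consider the classical multipole moment (see for instance \cite{BD})
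\[
M_H(s)=\int H(y)\int_{-1}^1F(s+\nu|y|,y)(1-\nu^2)^l\,d\nu\,dy .
\]
The integral converges absolutely, so $M_H$ is bounded and has mean zero. Let $\mathsf P_l$ be the Legendre polynomial. The Funk--Hecke formula, Rodrigues' formula and $l$ integrations by parts give
\begin{align*}
\int_{S^2}H(\omega)\mathcal R(s,\omega)\,d\omega&=2\pi\int H\Big(\frac y{|y|}\Big)\int_{-1}^1\mathsf P_l(\nu)F(s+\nu|y|,y)\,d\nu\,dy\\
&=\frac{2\pi}{2^l\,l!}\,\partial_s^lM_H(s).
\end{align*}
By Step 1, $M_H$ is a polynomial. It is bounded with mean zero, so $M_H\equiv0$.

For $a\in C_c^\infty(\R)$ define
\begin{equation}\label{eq:Phi}
\Phi_{a,H}(s,y)=H(y)\int_{-1}^1a(s-\nu|y|)(1-\nu^2)^l\,d\nu .
\end{equation}
Then $\iint F\,\Phi_{a,H}=\int aM_H=0$. The integral in \eqref{eq:Phi} is a multiple of a spherical mean of plane waves in $\R^{2l+3}$. It is thus a smooth radial wave in that dimension, and $\Phi_{a,H}$ is a smooth solution of $\Box\Phi=0$ in $\R^{1+3}$. Moreover, with a constant $\gamma_l>0$,
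\begin{equation}\label{eq:Phibound}
\Phi_{a,H}=\gamma_l\,a(s)H(y)+O(|y|^{l+2})\ \text{ as }y\to0,\qquad\|\Phi_{a,H}(\cdot,y)\|_{L^1}\lesssim|y|^l .
\end{equation}

\emph{Step 3: a smooth kernel near the origin.} The conclusions of Steps 1 and 2, and the bound $|F|\le|y|^{-p}$, are preserved by time translations, rotations and the scaling $F\mapsto\lambda^pF(\lambda\,\cdot)$. So it suffices to deduce from them that $|G_+F(0,x)|\le C_p$ for one fixed unit vector $x$.

Choose $\chi\in C^\infty(S^2)$ equal to $1$ near $-x$ and to $0$ near $x$. For $z=y-x\ne0$ define a distribution $\mathcal K_y$ on $\R$ by
\begin{equation}\label{eq:kernel}
\langle\mathcal K_y,\phi\rangle=\frac{\phi(|z|)}{4\pi|z|}-\frac1{8\pi^2}\int_{S^2}\chi(\omega)\phi'(\omega\cdot z)\,d\omega .
\end{equation}
Since $\partial_s\mathcal R(-\omega\cdot x,\omega)=0$, we have $G_+F(0,x)=\int\langle\mathcal K_y,F(\cdot,y)\rangle\,dy$.

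Let $\hat z=z/|z|$, and let $\bar\chi(\nu,\hat z)$ be the mean of $\chi$ over the circle $\{\omega\cdot\hat z=\nu\}$. Integration by parts in $\nu$ gives
\begin{multline*}
4\pi|z|\,\langle\mathcal K_y,\phi\rangle=(1-\chi(\hat z))\,\phi(|z|)+\chi(-\hat z)\,\phi(-|z|)\\
+\int_{-1}^1\partial_\nu\bar\chi(\nu,\hat z)\,\phi(\nu|z|)\,d\nu .
\end{multline*}
The total variation of $\bar\chi(\cdot,\hat z)$ is at most $\pi\|\nabla\chi\|_\infty$. So $\mathcal K_y$ is a measure of mass $O(|x-y|^{-1})$.

If $|y|\le c$ with $c$ small, then $\hat z$ is close to $-x$. The two point masses then vanish, and $\partial_\nu\bar\chi$ vanishes near $\nu=\pm1$. Hence $\mathcal K_y=k(s,y)\,ds$, where $k$ is smooth on $\R\times\{|y|\le c\}$ and supported in $|s|\le2$. By \eqref{eq:kernel}, $\Delta_y\langle\mathcal K_y,\phi\rangle=\langle\mathcal K_y,\phi''\rangle$. Thus $\Box k=0$.

\emph{Step 4: subtracting the Taylor expansion.} Suppose that $\tilde k$ is a smooth wave on $\R\times\{|y|\le c\}$, compactly supported in $s$, with $\tilde k=O(|y|^l)$. Then $\Delta_y\tilde k=\partial_s^2\tilde k=O(|y|^l)$. So the Taylor term of $\tilde k$ of degree $l$ in $y$ is harmonic. It has the form $\sum_ia_i(s)H_i(y)$ with $a_i\in C_c^\infty$. By \eqref{eq:Phibound}, subtracting $\gamma_l^{-1}\sum_i\Phi_{a_i,H_i}$ leaves a wave of the same kind which is $O(|y|^{l+1})$.

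Start from $k$ and do this for $l=0,\dots,L$. We obtain a finite sum $\Phi$ of functions \eqref{eq:Phi}, independent of $F$, with the following property. The measure $\mathcal K_y-\Phi(s,y)\,ds$ has mass $O(|y|^{L+1})$ for $|y|\le c$, and mass $O(|x-y|^{-1}+|y|^L)$ for $|y|\ge c$. Since $\iint F\Phi=0$,
\[
|G_+F(0,x)|\lesssim\int_{|y|\le c}|y|^{L+1-p}\,dy+\int_{|y|\ge c}\big(|x-y|^{-1}+|y|^L\big)|y|^{-p}\,dy .
\]
Both integrals are finite because $L<p-3<L+1$.
\end{proof}

\subsection{Unique continuation}

The following lemma is a version of \cite[Theorem 1.1]{ASh} for rough functions. We include a proof for completeness.

\begin{lem}\label{lem:carleman}
Let $0<\alpha<1$. Suppose that $|\psi(t,x)|\le C_n\jb x^{-n}$ for every $n$, and that $\Box\psi=F$ in distributions, where $|F|\lesssim\jb x^{-2-\alpha}|\psi|$. Then $\psi=0$.
\end{lem}

\begin{proof}
On $\mathcal E=\{|x|>|t|\}$ let $\sigma=(|x|^2-t^2)^{1/2}$ and $s=\log\sigma$. For $N\ge4$ let $\varphi(s)=N(2s+\alpha^{-1}\log\cosh\alpha s)$. Then
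\[
N\le\varphi'\le3N,\qquad\varphi''=N\alpha\sech^2\alpha s,\qquad|\varphi''''|\le4\varphi'' .
\]
We claim that
\begin{equation}\label{eq:carleman}
3\alpha N^3\iint_{\mathcal E}\frac{\sech^2\alpha s}{\sigma^{2}}\,e^{2\varphi}\psi^2\,dx\,dt\le\iint_{\mathcal E}\sigma^2e^{2\varphi}|\Box\psi|^2\,dx\,dt .
\end{equation}

First let $\psi\in C_c^\infty(\mathcal E)$. Write $\mathcal E=\R_s\times\{\sigma=1\}$. Then $dx\,dt=\sigma^4ds\,d\mathrm{vol}$, where $d\mathrm{vol}$ is the volume element of the hyperboloid $\{\sigma=1\}$. Also
\[
-\sigma^3\Box\psi=(\partial_s^2+\mathcal A)(\sigma\psi),
\]
where $\mathcal A+1$ is the Lorentzian Laplace--Beltrami operator of the hyperboloid. The operator $\mathcal A$ is symmetric and does not involve $s$. Put $\xi=e^\varphi\sigma\psi$. Then $-e^\varphi\sigma^3\Box\psi=\mathcal P\xi+\mathcal Q\xi$, where
\[
\mathcal P=\partial_s^2+\varphi'^2+\mathcal A,\qquad\mathcal Q=-2\varphi'\partial_s-\varphi'' .
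\]
In $L^2(ds\,d\mathrm{vol})$, $\mathcal P$ is symmetric and $\mathcal Q$ is antisymmetric. Since $[\mathcal A,\mathcal Q]=0$,
\[
\|(\mathcal P+\mathcal Q)\xi\|^2\ge\langle[\mathcal P,\mathcal Q]\xi,\xi\rangle=\int4\varphi''\xi_s^2+(4\varphi'^2\varphi''-\varphi'''')\xi^2\ge3N^2\int\varphi''\xi^2 .
\]
This is \eqref{eq:carleman}.

Next let $\psi$ be smooth, with all derivatives rapidly decreasing in $x$, uniformly in $t$. On $\mathcal E$ the weights grow at most polynomially in $|x|$, so a cutoff at large $|x|$ is harmless. Near the cone $e^\varphi\simeq\sigma^N$. A cutoff at $\sigma^2\simeq\eta$ therefore produces a commutator whose weighted square integral is $O(\eta^{N+1-4})$. This tends to $0$ with $\eta$, so \eqref{eq:carleman} holds for such $\psi$.

For $\psi$ as in the lemma, we mollify in space and time and use dominated convergence. This gives \eqref{eq:carleman} with both sides finite. Since $\sigma\le|x|$, we have $\sigma^2\jb x^{-2-\alpha}\lesssim\sech\alpha s$. So the right side of \eqref{eq:carleman} is at most a constant independent of $N$ times the integral on the left. Taking $N$ large gives $\psi=0$ in $\mathcal E$. The hypotheses are invariant under time translation, and the translates of $\mathcal E$ cover $\{x\ne0\}$.
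\end{proof}

\begin{thm}\label{thm:liouville}
Let $\beta'>2$. Suppose that $\psi=G_+F=G_-F$, that $F$ has mean zero, and that
\[
|\psi|\lesssim\jb x^{-1},\qquad|F|\lesssim\jb x^{-\beta'}|\psi| .
\]
Then $\psi=0$.
\end{thm}

\begin{proof}
Choose an irrational $\alpha\in(0,1)$ with $2+\alpha\le\beta'$. Suppose that $|\psi|\lesssim\jb x^{-1-n\alpha}$ for an integer $n\ge0$. Then $|F|\lesssim\jb x^{-p}$ with $p=3+(n+1)\alpha\notin\mathbb Z$. Lemma \ref{lem:division} and the boundedness of $\psi$ give $|\psi|\lesssim\jb x^{-1-(n+1)\alpha}$. By induction $\psi$ decays faster than every power of $|x|$, uniformly in $t$. Lemma \ref{lem:carleman} now applies.
\end{proof}

\end{document}
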